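\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\E{\mathbb{E}}
\def\D{\mathbb{D}}
\def\X{\mathcal{X}}
\def\w{\omega}
\def\e{\varepsilon}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Ergodicity of random infinite staircases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study infinite staircase translation surfaces whose widths, heights and twists form a stationary random sequence. Under mild moment assumptions we prove that, almost surely, the translation flow is conservative and ergodic in almost every direction. In particular, M\'alaga Sabogal's maps of $\Z\times\R/\Z$ are ergodic for Lebesgue almost every sequence of parameters. The proof rests on an equidistribution inequality for cylinders which holds on translation surfaces of arbitrary type.
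\end{abstract}
\maketitle

\section{Introduction}

On a compact translation surface, almost every directional flow is uniquely ergodic, by the theorem of Kerckhoff, Masur and Smillie \cite{KeMaSm}. A basic problem about surfaces of infinite area is to decide which of them are at least ergodic in almost every direction.

The positive answers in the literature are of two kinds. The first kind uses symmetry. It covers the regular staircase \cite{CoKe,HoHuWe} and other periodic surfaces \cite{HuWe,RaTr}; see also \cite{Ho}. Symmetry does not always suffice, since Fr\k{a}czek and Ulcigrai found periodic staircases which are non-ergodic in almost every direction \cite{FrUl}. The second kind uses Baire category. M\'alaga Sabogal and Troubetzkoy proved that the generic staircase with varying steps is uniquely ergodic in almost every direction \cite{MSTr}. Their surfaces have extremely narrow steps, so that the flow imitates a flow on a compact surface for a long time.

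Neither method applies to a surface which is typical in the sense of probability. The simplest example comes from the thesis of M\'alaga Sabogal \cite{MS}. Given $\alpha\in(\R/\Z)^\Z$, define a map of $\Z\times\R/\Z$ by
\begin{equation}\label{malaga}
T_\alpha(j,x)=\begin{cases}(j+1,\,x+\alpha_j)&\text{if } x+\alpha_j\in(0,\frac12),\\ (j-1,\,x+\alpha_j)&\text{if } x+\alpha_j\in(\frac12,1).\end{cases}
\end{equation}
She showed that $T_\alpha$ is conservative for almost every $\alpha$, and ergodic for Baire generic $\alpha$. Recurrence of other random staircases is proved in \cite{Tr}. Delecroix, Hubert and Valdez ask whether $T_\alpha$ is almost surely ergodic when the $\alpha_j$ are independent and identically distributed. They also ask whether a staircase with independent random heights is ergodic in almost every direction \cite[after Corollary 1.2.38]{DeHuVa}.

Our main result gives ergodicity in almost every direction for stationary random staircases (Theorem \ref{main}). It answers the first question for the uniform law and for almost every rotation of any law. It answers the second for laws with finite mean and some finite negative moment. No narrow steps, periodicity or independence are needed.

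The proof does not use recurrence in a moduli space. We first show that on any translation surface the cylinders are equidistributed, with an error which is square summable over all cylinders (Theorem \ref{cyl}). We then show that a staircase has so many cylinders, each concentrated on so few levels, that non-ergodicity would make this sum diverge.

\section{Definitions and main results}

\subsection{Ergodic theory}
An invertible map preserving a $\sigma$-finite measure is \textit{conservative} if it has no wandering set of positive measure. It is \textit{ergodic} if every invariant set is null or has null complement. A translation flow has these properties exactly when its return map to a global cross-section has them. We refer to \cite{Aa} for background.

\subsection{Staircases}
Let $\w=(w_j,h_j,\alpha_j)_{j\in\Z}$ with $w_j,h_j>0$ and $\alpha_j\in\R$, and put $\ell_j=w_{j-1}+w_j$. The \textit{$j$th level} is the cylinder $Z_j=(\R/\ell_j\Z)\times[0,h_j]$. We cut its bottom circle $X_j$ into the arcs
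$$I_j^-=(0,w_{j-1}),\qquad I_j^+=(w_{j-1},\ell_j),$$
and its top circle into the arcs
$$\hat I_j^+=(0,w_j)-\alpha_j,\qquad \hat I_j^-=(w_j,\ell_j)-\alpha_j.$$
The \textit{staircase} $S_\w$ is obtained by gluing $\hat I_j^+$ to $I_{j+1}^-$ and $\hat I_j^-$ to $I_{j-1}^+$ by translations, and discarding the endpoints of the arcs.

When $\alpha_j=-w_{j-1}$ this is a staircase of rectangles with opposite sides identified. Its $j$th row has height $h_j$ and consists of two rectangles of widths $w_{j-1}$ and $w_j$, the second of which lies directly under the first rectangle of the next row.

For $s\in\R$ consider the flow with velocity $(s,1)$. Its return map $T^{\w,s}$ to $\bigcup_jX_j$ preserves length. If $w_j=\frac12$ and $h_j=1$ for all $j$, then $T^{\w,s}$ is the map $T_{\alpha+s}$ of \eqref{malaga}.

\begin{theorem}\label{main}
Let $\w$ be a stationary random sequence such that
$$\bar A:=\E(\ell_0h_0)<\infty\qquad\text{and}\qquad \E(w_0^{-\gamma}+h_0^{-\gamma})<\infty\quad\text{for some }\gamma>0.$$
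Then almost surely the translation flow on $S_\w$ is conservative and ergodic in almost every direction.
\end{theorem}

The conclusion concerns the infinite area measure of each individual surface. Fubini's theorem gives the following consequences.

\begin{corollary}
For any stationary sequence $\alpha$ in $\R/\Z$ and almost every $s$, the map $T_{\alpha+s}$ is almost surely conservative and ergodic. In particular, $T_\alpha$ is conservative and ergodic for Lebesgue almost every $\alpha\in(\R/\Z)^\Z$. The same holds for $\alpha_j=j\beta+s$, for every $\beta$ and almost every $s$.
\end{corollary}

\begin{corollary}
Consider a staircase of rectangles of constant width, whose heights are independent and identically distributed with $\E(h_0+h_0^{-\gamma})<\infty$ for some $\gamma>0$. Almost surely it is conservative and ergodic in almost every direction.
\end{corollary}

\subsection{Cylinders}
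Let $S$ be a noncompact translation surface without singular points. Compact surfaces are included, after removing their singular or marked points. We write $|E|$ for the area of a set $E\subset S$.

A \textit{cylinder} is a maximal isometrically embedded copy of $(\R/c\Z)\times(0,h)$ with $h<\infty$. Its \textit{modulus} is $\md(C)=h/c$. Its \textit{tent function} $\Lambda_C$ equals $1$ on the central leaf, decreases linearly to $0$ at the boundary, and vanishes outside $C$.

\begin{theorem}\label{cyl}
Let $\mu$ be a finite signed measure on $S$. Suppose that $\left|\int u\,d\mu\right|^2\le M\int|\nabla u|^2$ for every compactly supported Lipschitz function $u$. Then
$$\sum_C\md(C)\left(\int\Lambda_C\,d\mu\right)^2\le 4M,$$
where the sum is over all cylinders of $S$, in all directions.
\end{theorem}

\subsection{Comparison with earlier results and methods}
Ergodicity cannot be replaced by unique ergodicity in Theorem \ref{main}. Indeed, periodic staircases are covered by the theorem, and these are never uniquely ergodic \cite[Theorem 1]{MSTr}.

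It is essential that each boundary circle is cut into two arcs. With three arcs, which is the case considered in \cite{MSTr}, the statement is false for stationary sequences because of \cite{FrUl}. We do not settle whether it holds there for independent steps, and we prove nothing about the wind-tree model.

Two ingredients of the proof have close relatives. The orthogonality used for Theorem \ref{cyl} is the one behind Forni's solution of the cohomological equation \cite{Fo}, which also exploits the boundary behavior of functions on a disc whose boundary is the circle of directions. Proposition \ref{many} is inspired by the genus zero case of the formula of Eskin, Kontsevich and Zorich \cite{EsKoZo} (see also \cite{AtEsZo}). That formula determines the asymptotic density of cylinders on a fixed sphere. We need a lower bound in finite time on spheres whose number of poles grows exponentially with the time.

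\section{Equidistribution of cylinders}

Let $(\xi,\eta)$ be the flat coordinates of $S$. For $\tau$ in the upper half-plane $\HH$ put $\zeta_\tau=\xi-\tau\eta$ and $g_\tau=|d\zeta_\tau|^2/\im\tau$. These flat metrics have the same area form and the same straight lines, and $g_i$ is the original metric. The Dirichlet energy of $g_\tau$ is
$$\mathcal E_\tau(u)=\frac1{\im\tau}\int\big(|\tau|^2u_\xi^2+2\re\tau\,u_\xi u_\eta+u_\eta^2\big).$$
A cylinder whose leaves have holonomy $(p,q)$ has $g_\tau$-modulus
\begin{equation}\label{poisson}
\md_\tau(C)=\frac{|C|\im\tau}{|p-\tau q|^2}.
\end{equation}
This is a multiple of the Poisson kernel with pole $p/q\in\R\cup\{\infty\}$.

\begin{proof}[Proof of Theorem \ref{cyl}]
Let $\mathcal H\subset L^2(S,\R^2)$ be the closure of the gradients of compactly supported Lipschitz functions, and let $\Pi$ be the orthogonal projection onto $\mathcal H$. The measure $\mu$ defines a bounded functional on $\mathcal H$, represented by a vector $V=(V_1,V_2)$. The form $\mathcal E_\tau$ is represented by a positive invertible operator $A_\tau$ which depends smoothly on $\tau$, and $A_i=\mathrm{Id}$. Put
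$$F(\tau)=\sup_u\frac{(\int u\,d\mu)^2}{\mathcal E_\tau(u)}=(V,A_\tau^{-1}V).$$

We claim that $F$ is superharmonic. By a linear change of coordinates it is enough to compute its Laplacian at $\tau=i$. There $\Delta A_\tau=2\,\mathrm{Id}$. The first derivatives of $A_\tau$ in the imaginary and real directions send $V$ to $\Pi W$ and $\Pi W^\perp$ respectively, where $W=(V_1,-V_2)$ and $W^\perp=(V_2,V_1)$ is its rotation by a right angle. Hence
$$\Delta F(i)=-2\|V\|^2+2\|\Pi W\|^2+2\|\Pi W^\perp\|^2.$$
By Stokes' theorem, $\mathcal H$ is orthogonal to its own rotation by a right angle. So $\|\Pi W\|^2+\|\Pi W^\perp\|^2\le\|W\|^2=\|V\|^2$, which proves the claim.

A tent function is a limit, uniformly and in energy, of compactly supported Lipschitz functions, and $\mathcal E_\tau(\Lambda_C)=4/\md_\tau(C)$. Parallel cylinders are disjoint. Testing with linear combinations of their tent functions gives, for each direction $s$,
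$$F(\tau)\ge F_s(\tau):=\frac14\sum_{C\text{ in direction }s}\md_\tau(C)\left(\int\Lambda_C\,d\mu\right)^2.$$
By \eqref{poisson}, $F_s$ is a multiple of the Poisson kernel with pole $s$. The greatest harmonic minorant of $F$ dominates every $F_s$, so its Herglotz measure contains the corresponding atom for every $s$. Therefore $\sum_sF_s(i)\le F(i)\le M$.
\end{proof}

We record two facts for later use. If two distinct cylinders meet, the leaves of each cross the other, so the product of their moduli is at most $1$. Thus \textit{cylinders of modulus larger than $1$ are pairwise disjoint}.

Next, fix $\tau_0\in\HH$ and write $m(C)=\md_{\tau_0}(C)$. Define $\tau(t,\theta)$ by
$$\frac{\tau-\tau_0}{\tau-\bar\tau_0}=e^{i\theta}\tanh t,$$
and let $s(\theta)$ be its limit as $t\to\infty$. The metrics $g_{\tau(t,\theta)}$ and $g_{\tau_0}$ are $e^t$-bi-Lipschitz. The $g_{\tau_0}$-angle between the directions $s(\theta)$ and $s(\theta')$ is $|\theta-\theta'|/2$. If $C$ has direction $s(\theta_C)$, then
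\begin{equation}\label{polar}
\md_{\tau(t,\theta)}(C)=\frac{m(C)}{e^{-2t}\cos^2\frac{\theta-\theta_C}2+e^{2t}\sin^2\frac{\theta-\theta_C}2}.
\end{equation}
We write $\langle\cdot\rangle$ for the mean over $\theta$ at a fixed value of $t$. The mean of a harmonic function is its value at $\tau_0$, while
\begin{equation}\label{drift}
\big\langle-\tfrac12\log\im\tau\big\rangle=-\tfrac12\log\im\tau_0+\log\cosh t.
\end{equation}

\section{Conformal coordinates on a staircase}\label{secConf}

By ergodic decomposition we may assume that the law of $\w$ is ergodic. Fix $\tau_0\in\HH$. For a large integer $t$ put
$$L=\lfloor e^{4t}\rfloor,\qquad y=\lceil(8/\gamma+3)t\rceil,$$
and let $\tau$ range over the disc bounded by the circle $\tau(t,\cdot)$.

In this section and the next, statements about an individual surface hold for almost every $\w$ and all $t\ge t_0(\w)$. Constants do not depend on $\w$, $t$ or $\tau$. We call a constant \textit{uniform} if it does not depend on $\tau_0$ either.

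By the ergodic theorem, the levels $1,\dots,L$ have total area $(\bar A+o(1))L$, and any $o(L)$ of them have total area $o(L)$. By the Borel--Cantelli lemma, $w_j,h_j\ge L^{-2/\gamma}$ for $0\le j\le L$.

\subsection{The quotient sphere}
Let $S^L$ be the compact surface made of $Z_1,\dots,Z_L$, with $\hat I_1^-$ glued to $I_1^-$ and $\hat I_L^+$ glued to $I_L^+$. We call these two new seams the \textit{closing arcs}. The maps $(\xi,\eta)\mapsto(-\alpha_j-\xi,h_j-\eta)$ exchange $I_j^\pm$ with $\hat I_j^\pm$, so they define an involution $\iota$ of $S^L$. Let $Q=S^L/\iota$. We regard functions on $Q$ also as functions on $S^L$.

Each $Z_j/\iota$ is a disc with two edges, two corners of angle $\pi$, and two interior cone points of angle $\pi$. Cone points of angle $\pi$ are called \textit{poles}. These discs are glued in a chain, and the two outer edges are folded at their midpoints. Thus $Q$ is a sphere with $2L+2$ poles and one other singular point $v$, of angle $2\pi L$. We choose the angular coordinate at $v$ so that the two corners of level $j$ occupy the intervals $\pm((j-1)\pi,j\pi)$.

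The following fact is well known for hyperelliptic surfaces of this type \cite{Li}.

\begin{lemma}\label{pocket}
Every cylinder of $S^L$ is $\iota$-invariant, and its central leaf projects to a segment joining two poles.
\end{lemma}

\begin{proof}
A generic leaf projects to a simple closed geodesic, which bounds a disc not containing $v$. Push the geodesic into this disc until it meets a singular point. The only singular points there are poles, so the limiting leaf is a segment between two poles. Its preimage is a regular closed leaf which is preserved by $\iota$.
\end{proof}

Let $f=f_\tau:Q\to\C\cup\{\infty\}$ be the conformal map for the coordinate $\zeta_\tau$ which sends $v$ to $\infty$ and two chosen poles to $0$ and $1$. If $a_1,\dots,a_{2L+2}$ are the images of the poles, then
$$d\zeta_\tau^2=\frac{\kappa\,dz^2}{\prod_\nu(z-a_\nu)}$$
for some $\kappa=\kappa(\tau)\ne0$. Write $g_\tau=\rho(z)^2|dz|^2$, and abbreviate $\rho(x)=\rho(f(x))$. For $E\subset\C$ let $\|E\|=\int_E\rho^2$, which is the area of $f^{-1}(E)$ in $Q$.

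The Beltrami coefficient of $\zeta_\tau$ depends holomorphically on $\tau$. By the Ahlfors--Bers theorem \cite{AhBe}, so does $f_\tau(x)$ for each fixed $x\ne v$. The function $\kappa$ is holomorphic too, since $\sqrt\kappa$ times a hyperelliptic integral equals the constant period $\ell_1$. Consequently, for distinct regular points $x,x'$,
\begin{equation}\label{harm}
\log|f(x)-f(x')|\quad\text{and}\quad\log\rho(x)+\tfrac12\log\im\tau\quad\text{are harmonic in }\tau.
\end{equation}

\subsection{Reference points near the vertex}
In $Q$, closed geodesics and segments between singular points have Euclidean length at least $L^{-2/\gamma}/2$. Hence their $g_\tau$-length is at least $100e^{-y}$.

The \textit{depth} of a point is $D=-\log\dist_\tau(\cdot,v)$. The set $\{D>y\}$ is a flat cone. On it, the angle and the depth form a conformal coordinate, which we call the \textit{logarithmic coordinate}. The derivative of $f$ in this coordinate has absolute value
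$$\sigma=e^{-D}/\rho.$$
When we pass from the Euclidean metric to $g_\tau$, depths change by at most $y/2$, and differences of angles change by at most $\pi$.

Divide the levels into \textit{windows} $W_k=\{j:10yk-5y<j\le10yk+5y\}$, and keep those contained in $[1,L]$. Let $p_k$ be the point with Euclidean angle $10\pi yk$ and Euclidean depth $4y$. Put
$$R_k=y\,\sigma(p_k)/4,\qquad B_k=\D(f(p_k),R_k)\subset\C,$$
and let $KB_k$ be the concentric disc of radius $KR_k$. If $\zeta_\tau$ is centered at $v$, then $e^{-D(p_k)}=|\zeta_\tau(p_k)|/\sqrt{\im\tau}$. Together with \eqref{harm}, this shows that \textit{$\log R_k$ is harmonic in $\tau$}.

The classical results (K), (L), (T) and (V) used below are stated in \S\ref{secTools}.

\begin{lemma}\label{balls}
\begin{enumerate}[(i)]
\item The discs $B_k$ are disjoint and lie in $f(\{D>2y\})$.
\item The values of $\sigma$ on $\{2y\le D\le5y\}$ differ by a factor at most $2L^2$.
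\item Let $K\ge1$ and $\lambda\ge2$. A point lies in $O(K^2\log\lambda)$ of the discs $KB_k$ with $R_k\in[r,\lambda r]$. In particular, it lies in $O(K^2t)$ of the discs $KB_k$ altogether.
\end{enumerate}
\end{lemma}

\begin{proof}
In the logarithmic coordinate, the discs of radius $y$ about the $p_k$ are disjoint and lie in $\{D>2y\}$. So (i) follows from (K).

For (ii), map the cone conformally to the exterior of the unit disc, so that depth $D$ corresponds to radius $e^{(D-y)/L}$, and apply (L).

For (iii), compare Euclidean areas in each dyadic range of radii, and then use (ii).
\end{proof}

Choose $H$ so that with probability larger than $1/2$ the numbers $w_{j-1},w_j,h_j$ lie in $[1/H,H]$. Call such a level $j$ \textit{regular}. Let $\X\subset S^L$ be the set of points $x\in Z_j$, with $j\in W_k$ for some $k$, such that:
\begin{enumerate}[(a)]
\item the Euclidean distance from $x$ to the closing arcs exceeds $e^{7t/2}$;
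\item $W_{k-1}$ and $W_{k+1}$ lie in $[1,L]$, and each contains at least $y$ regular levels;
\item $\ell_j\le t$, and the Euclidean ball of radius $1/t$ about $x$ in $Q$ is an embedded disc without singular points;
\item $x$ lies in no cylinder $C$ of $S_\w$ with $m(C)>\sqrt t$.
\end{enumerate}
This set does not depend on $\tau$. By the ergodic theorem, (a) and (b) exclude $o(L)$ levels, while (c) and (d) exclude a set of area $o(L)$. So $|S^L\setminus\X|=o(L)$.

By (a), the surfaces $S^L$ and $S_\w$ have the same cylinders of Euclidean circumference at most $e^{7t/2}$ through a point of $\X$. By (c), each $x\in\X$ is the center of an embedded nonsingular disc of $g_\tau$-radius $e^{-y}$ in $Q$. In particular $D(x)\le y$. For $x\in\X$ in the window $W_k$ we write $p=p_k$ and $R=R_k$.

\begin{lemma}\label{initial}
There is a constant $K_0>1$ such that at $\tau=\tau_0$ every $x\in\X$ satisfies
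$$|f(x)-f(p)|\le K_0R\qquad\text{and}\qquad\rho(x)R\ge1/(K_0t).$$
\end{lemma}

\begin{proof}
We construct many loops around $x$, working in the Euclidean metric. For $1\le i\le y/4$ let $j_i^\pm$ be the $i$th regular level of $W_{k\pm1}$, counted away from $W_k$. In each of the two discs $Z_{j_i^\pm}/\iota$ take a strip joining its two corners. Near the corners the strip is a sector of angle $\pi/3$, and elsewhere its geometry is bounded in terms of $H$. Cut the strips off at depth $4y+i$, and join their ends by two pieces of the band $\{4y+i-1<D<4y+i\}$, one at positive angles and one at negative angles.

This produces disjoint rings. Each consists of two pieces of bounded geometry, together with strips of width comparable to $1$ and total length $O(y)$ in the logarithmic coordinate. So each has modulus at least $c/y$, and the family of all their essential loops has modulus bounded below. The same is then true for $g_{\tau_0}$.

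Each of these loops separates $x$ from $v$, so its image contains a point at distance at least $|f(x)-f(p)|$ from $f(p)$. It also passes within logarithmic distance $y/2$ of $p$, so by (K) its image comes within $8R$ of $f(p)$. The family of curves crossing a round annulus with ratio of radii $\lambda$ has modulus $2\pi/\log\lambda$. This proves the first inequality.

For the second, apply (K) to the disc in (c), which does not contain $p$, and increase $K_0$.
\end{proof}

For $x\in\X$ let $\delta(x)=\dist(f(x),f(\{D\ge2y\}))$. This distance is attained at a point $x'$ of depth $2y$. The logarithmic disc of radius $y$ about $x'$ does not contain $x$. By (K) and Lemma \ref{balls}(ii),
\begin{equation}\label{delta}
\delta(x)\ge y\,\sigma(x')/4\ge R/(2L^2).
\end{equation}
We say that $x\in\X$ is \textit{$K$-good} at $\tau$ if
$$|f(x)-f(p)|\le KR,\qquad \delta(x)\ge t^{-7}R,\qquad \|\D(f(x),R)\|\le t^3.$$

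\begin{proposition}\label{good}
For each fixed $K>1$,
$$\big\langle|\{x\in S^L: x\text{ is not $K$-good}\}|\big\rangle\le\Big(\frac{\log K_0}{\log K}+o(1)\Big)\bar AL.$$
\end{proposition}

\begin{proof}
For $x\in\X$ the function $\log(|f(x)-f(p)|/R)$ is harmonic in $\tau$. It is nonnegative by Lemma \ref{balls}(i), and it is at most $\log K_0$ at $\tau_0$. By Markov's inequality, the first condition fails for a proportion at most $\log K_0/\log K$ of the angles $\theta$.

Now fix $\tau$ and consider points which satisfy the first condition. We show that those violating one of the other two lie in $O(L/t^2)$ windows. These windows contain $o(L)$ levels, so this will finish the proof.

Lemma \ref{balls}(iii) gives $\sum_k\|(K+1)B_k\|=O(tL)$. This settles the third condition.

For the second, put $Y=t^3$. Consider the $O(L/Y)$ points of depth $y+Y$ whose angles are multiples of $Y$. Suppose that $\delta(x)<t^{-7}R$, and let $x'$ be as in \eqref{delta}. Let $x''$ be one of our points whose angle is within $Y$ of the angle of $x'$. Apply (K) in the logarithmic disc of radius $2Y$ which is tangent to $\{D=y\}$ at the angle of $x'$. The hyperbolic distance from $x'$ to $x''$ in this disc is $\log(Y/y)+O(1)$, so
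$$|f(x'')-f(x')|=O(Y^2\sigma(x')/y)=O(Y^2\delta(x))=O(R/t).$$
Hence $f(x'')\in(K+1)B_k$. By Lemma \ref{balls}(iii) this can happen for only $O(tL/Y)$ windows.
\end{proof}

\section{Abundance of cylinders}\label{secMany}

For $n\ge1$, a cylinder of $S_\w$ belongs to \textit{generation $n$} if $e^{-2n}<m(C)\le e^{-2n+2}$. Put
$$\beta_n=\E\sum_{C\text{ of generation }n}m(C)\,|C\cap Z_0|.$$

\begin{proposition}\label{many}
There is a uniform constant $c_*>0$ such that
$$\liminf_{N\to\infty}\frac1N\sum_{n\le N}\beta_n\ge c_*.$$
\end{proposition}

The idea is that, by \eqref{drift} and \eqref{harm}, the mean of $\log(\rho(x)R)$ grows like $t$. We will see that only cylinders can account for this growth.

Fix $\tau$ and $x\in\X$. Number the poles so that their distances $r_\nu=|a_\nu-f(x)|$ increase. Put $\bar r_\nu=\min(r_\nu,R)$, and let $\D_r=\D(f(x),r)$. Let $P(r)$ be $r$ times the geometric mean of $\rho$ on $\partial\D_r$. By Jensen's formula,
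\begin{equation}\label{jensen}
P(r)=r\rho(x)\prod_{r_\nu<r}(r_\nu/r)^{1/2}.
\end{equation}
Since $P(r)/r$ is nonincreasing, the inequality between the arithmetic and geometric means gives
\begin{equation}\label{amgm}
\pi P(r)^2\le\|\D_r\|.
\end{equation}

\begin{lemma}\label{rnu}
For $\nu\ge3$ we have $r_\nu\ge e^{-8y/(\nu-2)}\delta(x)$. In particular $r_3\ge e^{-11y}R$.
\end{lemma}

\begin{proof}
Suppose that $r_\nu<r<\delta(x)$, and put $b=e^{-2y}$. Let $x'$ be a regular point with $f(x')\in\partial\D_r$. Its flat distance from $v$ is at least $b$, and at least two of the $a_i$ lie within $2r$ of $f(x')$. We claim that $\rho(x')\ge b/(80r)$.

If no pole lies within flat distance $b/10$ of $x'$, the disc of that radius about $x'$ is embedded, and the claim follows from (K). Otherwise let $\zeta$ be the flat coordinate centered at such a pole, normalized so that $g_\tau=|d\zeta|^2$. Then $f=\psi(\zeta^2)$, where $\psi$ is univalent on the disc of radius $b^2/4$ and omits all the other $a_i$. By (K) we have $|\psi'|\le40r/b^2$ at the point corresponding to $x'$. Thus $1/\rho(x')=2|\zeta\psi'|\le8r/b$, and the claim holds.

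It follows that $P(r)\ge b/80$. On the other hand, \eqref{jensen} and \eqref{amgm} give
$$P(r)\le P(r_\nu)(r_\nu/r)^{(\nu-2)/2}\le e^{y}(r_\nu/r)^{(\nu-2)/2}.$$
This proves the first assertion. The second follows from \eqref{delta}.
\end{proof}

We say that $x$ is \textit{$\nu$-isolated} if $\bar r_{\nu+1}\ge t^3r_\nu$.

\begin{lemma}\label{isolated}
\begin{enumerate}[(i)]
\item If $x$ is $2$-isolated, it lies in a cylinder of $S^L$ with $\md_\tau\ge\frac1{200}\log(\bar r_3/\bar r_2)\ge1$.
\item For each fixed $\nu\ge3$ there is a uniform $c_\nu>0$ with the following property. If $x$ is $\nu$-isolated, then in some disc centered at $f(x)$ the images of the cylinders with $\md_\tau\ge c_\nu$ fill a proportion at least $c_\nu$ of the measure $\|\cdot\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\nu\ge2$ be fixed and let $r=\bar r_{\nu+1}/2$. Write
$$\frac{d\zeta_\tau^2}{\im\tau}=\frac{G(z)\,dz^2}{(z-a_1)\cdots(z-a_\nu)},$$
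where $G$ is holomorphic and has no zeros in $\D_{2r}$. We first show that $G$ is almost constant near $f(x)$.

On $\partial\D_r$ the mean value inequality gives $\rho^2=O(L/r^2)$, so $|G|=O(Lr^{\nu-2})$ on $\D_r$. At the center, (K) gives $\rho(x)\ge e^{-y}/(4r_1)$, so $|G(f(x))|\ge e^{-2y}r_3^{\nu-2}/16$. Since $r\le R$, Lemma \ref{rnu} shows that $\log|G/G(f(x))|\le O(t)$ on $\D_r$. The Borel--Carath\'eodory inequality now yields
\begin{equation}\label{almost}
G=(1+O(1/t))\,G(f(x))\qquad\text{on }\D_{\bar r_{\nu+1}/t^2}\supset\D_{tr_\nu}.
\end{equation}
Over this disc we identify $S^L$ with the \textit{model surface} $u^2=(z-a_1)\cdots(z-a_\nu)$, which carries the form $\sqrt{G(f(x))}\,dz/u$.

(i) For $\nu=2$ the model is an infinite flat cylinder, whose leaves project to the ellipses with foci $a_1,a_2$. The ellipse through $f(x)$ has semi-major axis at most $r_2$. Hence the flat annulus centered on the leaf of $x$, of modulus $\frac1\pi\log(\bar r_3/(2t^2r_2))$, lies over the disc in \eqref{almost}. Apply Lemma \ref{perturb} of the appendix.

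(ii) Normalize so that $f(x)=0$, $r_\nu=1$ and $|G(0)|=1$. In this paragraph all constants depend only on $\nu$. The model is compact, and its area $\mathcal A$ is bounded below. Mark the points over $\infty$. By (V) there is a cylinder of area at least $c\mathcal A$ and circumference at most $\sqrt{\mathcal A}/c$. Its modulus and its height are therefore bounded below. A point over $z$, with $|z|\ge2$, is within distance $O(|z|^{1-\nu/2})$ of a marked point. So the middle half of this cylinder lies over $\D_b$ for a constant $b$. By \eqref{almost} and Lemma \ref{perturb}, a definite part of it lies in a cylinder of $S^L$ whose modulus is bounded below. Since $\|\D_b\|\le\mathcal A$, the disc $\D_b$ has the required property.
\end{proof}

\begin{proof}[Proof of Proposition \ref{many}]
We write $[\cdot]$ for the mean over $\theta$ and over $x\in\X$. By \eqref{drift}, \eqref{harm} and Lemma \ref{initial},
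\begin{equation}\label{growth}
[\log(\rho(x)R)]\ge t-o(t).
\end{equation}
By \eqref{jensen},
\begin{equation}\label{four}
\log(\rho(x)R)=\log P(\bar r_2)+\frac12\log\frac{\bar r_2}{\bar r_1}+\log\frac{\bar r_3}{\bar r_2}+\log\frac R{\bar r_3}.
\end{equation}
We estimate the four terms.

\textit{The second term has bounded mean.} Let $a$ be one of the $a_i$, and let $d$ be its distance to the nearest other one. The function $|z-a|\rho^2$ is subharmonic on $\D(a,d)$, so $r\mapsto\|\D(a,r)\|$ is convex for $r<d$. Let $\e\le1/4$. If $a$ is the pole nearest to $f(x)$ and $r_1\le\e r_2$, then $r_1\le2\e d$. By convexity $\|\D(a,2\e d)\|\le4\e\|\D(a,d/2)\|$. The discs $\D(a,d/2)$ are disjoint, so $r_1\le\e r_2$ holds on a proportion at most $4\e$ of the area of $Q$. This suffices, because $\bar r_2/\bar r_1\le r_2/r_1$.

\textit{The third term.} By Lemma \ref{isolated}(i) it is at most $3\log t+200\,\Sigma$, where $\Sigma$ is the sum of $\md_\tau(C)$ over the cylinders $C\ni x$ of $S^L$ with $\md_\tau(C)\ge1$.

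\textit{The first and fourth terms.} By \eqref{amgm} and Lemma \ref{rnu}, their sum is always at most $12y$, hence at most $C_1t$ for a uniform $C_1$. Choose a uniform $\nu_0\ge4$ with $8y/(\nu_0-2)\le t/4$. Call $x$ \textit{isolated} if it is $\nu$-isolated for some $3\le\nu<\nu_0$. If $x$ is $K$-good and not isolated, then
$$\log P(\bar r_2)\le\tfrac32\log t,\qquad\log\frac R{\bar r_{\nu_0}}\le\frac t4+7\log t,\qquad\log\frac{\bar r_{\nu_0}}{\bar r_3}\le3\nu_0\log t.$$
By Proposition \ref{good} we can choose $K$ so that the points which are not $K$-good contribute at most $t/4$ to the mean.

Inserting these bounds in \eqref{growth} and \eqref{four}, we obtain
\begin{equation}\label{alt}
C_1[\mathbf 1_{\text{isolated}}]+\frac{200}t[\Sigma]\ge\frac12-o(1).
\end{equation}

Let $c_0=\min(1,c_3,\dots,c_{\nu_0})$. By Lemma \ref{isolated}(ii) and the Besicovitch covering theorem, the area of the set of isolated points is at most a uniform multiple of the area covered by the cylinders with $\md_\tau\ge c_0$. Such cylinders have Euclidean circumference $O(e^t\sqrt L)=O(e^{3t})$. Those which meet $\X$ are therefore cylinders of $S_\w$, and the others cover an area $o(L)$.

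It remains to pass from $\tau$ to $\tau_0$. By \eqref{polar}, the inequality $\md_\tau(C)\ge c_0$ forces $m(C)\ge c_0e^{-2t}$, and it holds for a proportion $O(e^{-t}\sqrt{m(C)})$ of the angles. In generation $n$ this proportion is $O(e^{n-t}m(C))$. The cylinders with $m(C)>1$ are disjoint, so by dominated convergence their expected contribution to the covered area is $o(L)$.

As for $\Sigma$, we have $\langle\md_\tau(C)\rangle=m(C)$. Using condition (d), we get
$$\langle\Sigma\rangle\le\sqrt t+\sum_{C\ni x\text{ of generation}\le t+1}m(C).$$
Now take expectations in \eqref{alt}, using stationarity and Fatou's lemma. There are uniform constants $c,C_2>0$ such that for all large $t$,
$$\sum_{n\le t+C_2}e^{n-t}\beta_n+\frac1t\sum_{n\le t+1}\beta_n\ge c.$$
Summing over $N/2<t\le N$ proves the proposition.
\end{proof}

\section{Proof of the staircase result}

\begin{proof}[Proof of Theorem \ref{main}]
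We argue by contradiction. If ergodicity fails, long orbit segments are not equidistributed, and neither are the cylinders which they follow. A cylinder of generation $n$ has its good points in $O(n\log n)$ levels. We will deduce that the sum in Theorem \ref{cyl} is bounded below by a multiple of $\sum1/(n\log n)$.

For fixed $s$, the event that $T^{\w,s}$ is conservative and ergodic is shift invariant, so it has probability $0$ or $1$. Suppose that the set $\mathcal N$ of those $s$ for which it has probability $0$ has positive measure. Put $\e=10^{-6}c_*/\bar A$. Choose $\tau_0$ close above a density point of $\mathcal N$, so that $s(\theta)\in\mathcal N$ for a proportion at least $1-\e$ of the angles. This choice is possible because $c_*$ is uniform. Then choose $K$ with $\log K_0/\log K\le\e$.

\medskip\noindent\textit{Test functions.}
For $j,d,l\in\Z$ let $e^j_{d,l}$ be the function equal to $\exp(2\pi il\xi/\ell_{j+d})$ on $X_{j+d}$, and to $0$ on the other circles. Put
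\begin{equation}\label{test}
\chi^j_{d,l}=e^j_{d,l}-\Big(\frac1{\ell_j}\int e^j_{d,l}\Big)\mathbf 1_{X_j}.
\end{equation}
Call level $j$ \textit{$J$-bounded} if all widths and heights with index within $J+1$ of $j$ lie in $[1/J,J]$.

Let $x\in Z_j$, and let $z$ be the point where its backward trajectory in direction $s$ first meets $X_j$. We call $x$ \textit{$J$-biased} for $s$ if $|s|\le J$, level $j$ is $J$-bounded, and there are $|d|,|l|\le J$ with the following property. For every $q\ge J$, the sum of $\chi^j_{d,l}$ along the trajectory of $z$ during the time $[0,q)$ has absolute value at least $V/J$. Here $V$ is the number of visits to $X_j\cup X_{j+d}$ during that time.

By Lemma \ref{hopf} of the appendix, if $s\in\mathcal N$ then almost surely almost every point is $J$-biased for all large $J$. Fix $J$ such that
\begin{equation}\label{biased}
\E\big\langle|\{x\in Z_0:x\text{ is not $J$-biased for }s(\theta)\}|\big\rangle\le2\e\bar A.
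\end{equation}

If level $j$ is $J$-bounded, put
$$\Phi_j(C)=\sum_{|d|,|l|\le J}\Big|\int\Lambda_C\,\chi^j_{d,l}\,d\xi\Big|^2,$$
and otherwise put $\Phi_j(C)=0$. The measures $\chi^j_{d,l}\,d\xi$ have total mass zero. By the trace and Poincar\'e inequalities on $Z_{j-J}\cup\dots\cup Z_{j+J}$, their real and imaginary parts satisfy the hypothesis of Theorem \ref{cyl} for the metric $g_{\tau_0}$, with a constant depending only on $J$ and $\tau_0$. Hence
\begin{equation}\label{summable}
\sum_{n\ge1}\Psi_n<\infty,\qquad\text{where}\quad\Psi_n=\E\sum_{C\text{ of generation }n}m(C)\Phi_0(C).
\end{equation}

\medskip\noindent\textit{Cylinders close to the flow direction.}
Let $n$ be large. We use the notation of Section \ref{secConf} with $t=n+3$ and $\tau=\tau(t,\theta)$. If $t<t_0(\w)$, we declare that no point is $K$-good.

Let $\mathcal C(\theta)$ be the set of cylinders of generation $n$ with $|\theta-\theta_C|\le e^{-2t}$. By \eqref{polar} they have $\md_\tau>100$, so they are disjoint. A given cylinder of generation $n$ belongs to $\mathcal C(\theta)$ for a proportion of the angles between $e^{-8}m(C)/\pi$ and $m(C)$.

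A point of $C\in\mathcal C(\theta)$ is \textit{useful} if it lies in the middle half of $C$, is $K$-good, and is $J$-biased for $s(\theta)$. Let $U_j(C)$ be the area of the set of useful points of $C$ in $Z_j$, and let $U(C)=\sum_{j=1}^LU_j(C)$. The averages $|S^L|/L$ are uniformly integrable, so Proposition \ref{good} also holds in expectation. Together with \eqref{biased} it gives
\begin{equation}\label{useful}
\E\Big\langle\sum_{C\in\mathcal C(\theta)}U(C)\Big\rangle\ge\Big(\frac{e^{-8}}{2\pi}\beta_n-3\e\bar A-o(1)\Big)L.
\end{equation}

Suppose that $C$ has a useful point. Its direction is very close to $s(\theta)\in[-J,J]$. So its vertical period $q$ and its horizontal width $\varpi=|C|/q$ are comparable to its circumference and its height. Condition (c) gives $\varpi\le t$, so the circumference is $O(te^{2n})$. Thus $C$ is a cylinder of $S^L$. By Lemma \ref{pocket}, $\mathcal C(\theta)$ contains at most $L+1$ cylinders with a useful point.

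\medskip\noindent\textit{The useful points of a cylinder lie in $O(n\log n)$ levels.}
By Lemma \ref{pocket}, the middle half and the middle three quarters of $C$ project to two nested discs in $Q$. The ring between them has modulus larger than $12$. Every $p_k$ lies outside the larger disc, because it is within $e^{-3y}$ of $v$, while the height of $C$ exceeds $100e^{-y}$.

Let $x,x'$ be useful points of $C$ in the windows $W_k,W_{k'}$. By (T),
$$|f(x)-f(p_{k'})|\le2|f(x')-f(p_{k'})|\le2KR_{k'}.$$
Hence $t^{-7}R_k\le\delta(x)\le2KR_{k'}$, and the same holds with $k$ and $k'$ exchanged. Fix $x$ and apply Lemma \ref{balls}(iii) to the point $f(x)$. It shows that there are only $O(\log t)$ possible values of $k'$. Each window has $10y=O(n)$ levels, which proves the assertion.

In particular $U(C)=O(n\log n)$, since $J$-bounded levels have bounded area. There are $O(Le^{-n})$ of our cylinders with $|C|>e^n$, and those with $|C|<e^{-n}$ have total area $O(Le^{-n})$. We remove both kinds from $\mathcal C(\theta)$, and \eqref{useful} remains true. The remaining cylinders with a useful point satisfy $\varpi=O(e^{-n/2})$ and $q\ge ce^{n/2}$.

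\medskip\noindent\textit{These cylinders are not equidistributed.}
Let $x\in Z_j$ be a useful point of $C$, and let $z,d,l$ be as in the definition of a biased point. The $g_{\tau_0}$-angle between $s(\theta)$ and the direction of $C$ is at most $m(C)/800$. So the trajectory of $x$ stays in $C$ during the time $[-q,q]$, and the trajectory of $z$ stays in $C$ during $[0,q)$.

The circles $X_i$ meet $C$ in horizontal segments of length $\varpi$. During the time $[0,q)$ the trajectory of $z$ crosses each of these segments exactly once. On each segment $\Lambda_C$ has integral $\varpi/2$, and $\chi^j_{d,l}$ varies by $O(\varpi)$. Therefore, for large $n$,
$$\Big|\int\Lambda_C\,\chi^j_{d,l}\,d\xi\Big|\ge\frac{\varpi V}2\Big(\frac1J-O(\varpi)\Big)\ge\frac{|C\cap Z_j|}{4Jh_j}\ge\frac{U_j(C)}{4J^2}.$$
Thus $\Phi_j(C)\ge cU_j(C)^2$.

\medskip\noindent\textit{Conclusion.}
For given $\w$ and $\theta$ there are $O(Ln\log n)$ pairs $(C,j)$ with $U_j(C)>0$. By stationarity and the Cauchy--Schwarz inequality,
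$$L\Psi_n\ge c\,\E\Big\langle\sum_{C\in\mathcal C(\theta)}\sum_{j=1}^LU_j(C)^2\Big\rangle\ge\frac{c'}{Ln\log n}\Big(\E\Big\langle\sum_{C\in\mathcal C(\theta)}U(C)\Big\rangle\Big)^2.$$
By \eqref{useful} and the choice of $\e$, for all large $n$,
$$\Psi_n\ge\frac{c''\,b_n}{n\log n},\qquad\text{where}\quad b_n=\max(\beta_n-c_*/2,\,0)^2.$$
Proposition \ref{many} gives $\liminf\frac1N\sum_{n\le N}b_n\ge c_*^2/4$. Summation by parts then shows that $\sum b_n/(n\log n)$ diverges. This contradicts \eqref{summable}.

Hence $\mathcal N$ is a null set, and Fubini's theorem completes the proof.
\end{proof}

\section{Appendix}

\subsection{Ratio averages of a non-ergodic map}

\begin{lemma}\label{hopf}
Suppose that $T=T^{\w,s}$ is not both conservative and ergodic, and let $j\in\Z$. Then for almost every $z\in X_j$ there are $d,l$ such that
$$\frac{\sum_{k<N}\chi^j_{d,l}(T^kz)}{\sum_{k<N}\mathbf 1_{X_j\cup X_{j+d}}(T^kz)}$$
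converges to a nonzero limit.
\end{lemma}

\begin{proof}
Let $\varphi\in L^1$. For almost every $z\in X_j$, the ratio of the Birkhoff sums of $\varphi$ and $\mathbf 1_{X_j}$ converges to a finite limit $\varphi^*(z)$. On the conservative part this is Hopf's theorem, and on the dissipative part both series converge. So it suffices to prove that the set $E_0\subset X_j$ on which all the $(\chi^j_{d,l})^*$ vanish is null.

Suppose that it is not. A nonempty finite set is not equidistributed on $X_j$, so $E_0$ lies in the conservative part, up to a null set. Let $E$ be any invariant subset of $\bigcup_kT^kE_0$ of positive measure. Hopf's theorem gives $\int_E\varphi=\int_{E\cap X_j}\varphi^*$. Hence $\int_E\chi^j_{d,l}=0$ for all $d,l$. By \eqref{test}, the function $\mathbf 1_E$ is then almost everywhere constant on each circle, with the same constant on all circles. So $E$ has full measure, and $T$ is conservative and ergodic, a contradiction.
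\end{proof}

\subsection{Stability of cylinders}

\begin{lemma}\label{perturb}
For each $c>0$ there is $\e>0$ with the following property. Let $A$ be an annulus which, for a holomorphic form $\phi_0$, is isometric to a flat cylinder of modulus $h\ge c$. Let $\phi$ be a holomorphic form on $A$ with $|\phi/\phi_0-1|\le\e$. Then the middle third of $A$ lies in an annulus of closed $\phi$-geodesics of modulus at least $h/4$.
\end{lemma}

\begin{proof}
We may assume that $A=\{0<\im u<h\}/\Z$ and $\phi_0=du$. The period of $\phi$ is $\lambda=1+O(\e)$. The function $\im\int\phi/\lambda$ is single valued, and its gradient is within $O(\e)$ of the vertical unit vector. For small $\e$, its level curves through the middle third are closed graphs over $\R/\Z$. They are $\phi$-geodesics, and the values of the function on them fill an interval of length at least $h/4$.
\end{proof}

\subsection{Quoted results}\label{secTools}
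The modulus of a ring is normalized as for cylinders. For the first three statements see \cite{Ah,Po}.

\begin{itemize}
\item[(K)] (Koebe.) Let $\psi$ be univalent on a disc $G$ with center $u_0$ and radius $r$. Its image contains the disc of radius $r|\psi'(u_0)|/4$ about $\psi(u_0)$. If $|u-u_0|\le r/2$, then $|\psi(u)-\psi(u_0)|\le2r|\psi'(u_0)|$. If $u,u'\in G$ are at hyperbolic distance $d$, in curvature $-1$, then
$$|\psi(u')-\psi(u)|\le e^{2d}\dist(u,\partial G)\,|\psi'(u)|.$$

\item[(L)] (L\"owner.) If $\psi(u)=bu+b_0+b_1/u+\cdots$ is univalent on $\{|u|>1\}$, then
$$1-|u|^{-2}\le|\psi'(u)/b|\le(1-|u|^{-2})^{-1}.$$

\item[(T)] (Teichm\"uller.) If a ring of modulus larger than $1/2$ separates $\{z_1,z_2\}$ from $\{z_3,\infty\}$, then $|z_1-z_2|\le|z_1-z_3|$.

\item[(V)] (Vorobets \cite{Vo}.) A compact translation surface of area $\mathcal A$, with a nonempty finite set of singular or marked points, contains a cylinder of area at least $c\mathcal A$ and circumference at most $\sqrt{\mathcal A}/c$ which avoids these points. Here $c>0$ depends only on their total cone angle.
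\end{itemize}

\end{document}
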